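\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Leaf}{Leaf}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\eu}{eu}
\newcommand{\JW}{{}^{J}W}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sI}{\mathsf{I}}
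\newcommand{\sS}{\mathsf{s}}

\title{Restriction formula for the elliptic stable basis of Slodowy varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a restriction formula for the elliptic stable basis of every parabolic Slodowy variety, in any Lie type and for any nilpotent element. We deduce 3d mirror symmetry of stable bases for Langlands dual parabolic Slodowy varieties. At the zero nilpotent, the cohomological form of our formula is Su's formula for the Springer resolution.
\end{abstract}

\maketitle

\section{Introduction}

Stable envelopes were introduced in cohomology by Maulik and Okounkov \cite{MO}, and in elliptic cohomology by Aganagic and Okounkov \cite{AO,Ok}. For the Springer resolution, Su \cite{Su} wrote their restrictions to the fixed points as sums over subwords. Here we prove such a formula in elliptic cohomology for the preimage in $T^*(G/P)$ of the Slodowy slice through an arbitrary nilpotent element. The fixed points need not be isolated.

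We begin with notation. Let $G$ be a simply connected complex semisimple group, $H\subset B$ a maximal torus and a Borel subgroup, $\Delta\subset R^+$ the simple and positive roots, and $W$ the Weyl group. A subset $I\subset\Delta$ determines a parabolic subgroup $P_I\supset B$ with nilradical $\fn_I$, a root system $R_I$, a Weyl group $W_I$ with longest element $w_I$, and the half sums $\rho_I,\rho_I^\vee$ of its positive roots and coroots. Fix $J\subset\Delta$. Let $L\supset H$ be the Levi subgroup of $P_J$, let $A$ be its connected center, and put $\fu=\fn_J$. Fix any $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak l$ with $h\in\mathfrak h$, allowing $e=0$. The Slodowy varieties are
\[
X_I=\{(gP_I,\zeta)\mid \zeta\in \Ad_g\fn_I\cap(e+\fg^f)\}\subset T^*(G/P_I),\qquad X=X_\emptyset .
\]
An element $(a,t)$ of $T=A\times\mathbb C^*$ acts on $G/P_I$ by $at^h$ and on $\fg$ by $t^{-2}\Ad(at^h)$. The equivariant parameters are a point of $\fa$, also written $a$, and the weight $\hbar$ of $t^2$. The K\"ahler parameter is a point $\lambda\in\mathfrak h^*$ with $\lambda_\alpha=0$ for $\alpha\in I$, where $\lambda_\gamma=\langle\lambda,\gamma^\vee\rangle$.

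Let $F$ be the variety $X$ formed for the group $L$, and let $\xi_\nu\in H^2_T(F)$ be the Chern class of the line bundle $L\times_{B\cap L}\mathbb C_\nu$. The fixed locus $X^A$ consists of copies $F_w$ of $F$, indexed by the set $\JW$ of minimal representatives of $W_J\backslash W$. For a class $m$ on $F_w$, let $\stab_\lambda(w,m)$ be its elliptic stable envelope for the negative chamber (Section \ref{sec stable}), and let $|_y$ denote restriction to $F_y$. With $\theta$ the odd Jacobi theta function, set
\[
\sP(\mu,\beta)=\frac{\theta(\hbar)\theta(\beta-\mu)}{\theta(\mu)\theta(\beta-\hbar)},\qquad
\sQ(\mu,\beta)=\frac{\theta(\beta)\theta(\mu-\hbar)}{\theta(\mu)\theta(\beta-\hbar)},\qquad
n_w(\lambda)=\prod_{\gamma>0,\ w\gamma<0}\frac{\theta(\lambda_\gamma-\hbar)}{\theta(\lambda_\gamma)} .
\]
Let $\Theta(\fu^f)$ be the product of $\theta$ over the $T$-weights of $\fu^f$. For $\alpha\in J$, let $\sS_\alpha$ be the Springer action of the reflection $s_\alpha$ on $H_T^*(F)$, and put
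\begin{equation}\label{T}
\sT^L_{s_\alpha}(\lambda)=\sP(\xi_\alpha,\lambda_\alpha)+\frac{\sQ(\xi_\alpha,\lambda_\alpha)}{\xi_\alpha-\hbar}\,(\xi_\alpha\sS_\alpha-\hbar).
\end{equation}
The apparent poles at $\xi_\alpha=0$ and $\xi_\alpha=\hbar$ cancel. These operators extend to $W_J$ by $\sT^L_{uu'}(\lambda)=\sT^L_u(u'\lambda)\sT^L_{u'}(\lambda)$. Our main result is the following.

\begin{thm}\label{main B}
Let $w,y\in\JW$, and let $y=\sigma_1\cdots\sigma_l$ be a reduced expression, with $\sigma_j$ the reflection in the simple root $\alpha_j$. For $K\subset\{1,\dots,l\}$, let $\sigma_K$ be the ordered product of the $\sigma_j$ with $j\in K$. Then
\[
\stab_\lambda(w,m)|_y=\frac{\Theta(\fu^f)}{n_w(\lambda)}\sum_{K:\ \sigma_K\in W_Jw}\ \prod_{j\notin K}\sP(\mu_j,\xi_{\beta_j})\prod_{j\in K}\sQ(\mu_j,\xi_{\beta_j})\cdot \sT^L_{\sigma_Kw^{-1}}(w\lambda)\,m,
\]
where $\beta_j=\sigma_1\cdots\sigma_{j-1}\alpha_j$ and $\mu_j=\langle\sigma_{K\cap(j,l]}\lambda,\alpha_j^\vee\rangle$.
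\end{thm}

For general $I$, the locus $X_I^A$ is a union of Slodowy varieties $F^I_w$ of $L$, indexed by the minimal representatives $w$ of $W_J\backslash W/W_I$. A Lagrangian correspondence gives a map $\sI_w$ from classes on $F^I_w$ to classes on $F$. It has the explicit left inverse \eqref{inverse}, so the next theorem determines all restrictions on $X_I$.

\begin{thm}\label{main P}
For minimal double coset representatives $w$ and $y$,
\[
\sI_y\big(\stab^I_\lambda(w,m)|_y\big)=\prod_{\beta\in yR_I^+\setminus R_J}\theta(\xi_\beta-\hbar)^{-1}\cdot\stab_{\lambda-\hbar\rho_I}(w,\sI_wm)|_y .
\]
\end{thm}

When $e$ is regular in $\mathfrak l$, we write $X(J,I)$ for $X_I$. Its fixed points are isolated, and all the operators $\sT^L_u$ and $\sI_w$ equal $1$. Let $X^\vee(I,J)$ be the variety built from the dual root system, with $I$ and $J$ exchanged. Inversion in $W$ matches the fixed points of the two varieties. In the next theorem, the subscript is the chamber, and the arguments are the equivariant parameter, the K\"ahler parameter and $\hbar$.

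\begin{thm}\label{mirror}
For every $G$, all $I,J\subset\Delta$, and all fixed points $w,y$ of $X(J,I)$,
\[
\frac{\stab_-(w)|_y}{\stab_-(y)|_y}(a,\lambda,\hbar)=(-1)^{l(y)-l(w)}\,\frac{\stab^\vee_+(y^{-1})|_{w^{-1}}}{\stab^\vee_+(w^{-1})|_{w^{-1}}}(\lambda,-a,-\hbar).
\]
\end{thm}

Su's formula, modeled on Billey's \cite{Bi}, was extended to K-theory by Su, Zhao and Zhong \cite{SZZ}. Rim\'anyi and Weber \cite{RW1}, and then Kumar, Rim\'anyi and Weber \cite{KRW}, defined elliptic Schubert classes. Lenart, Xiong and Zhong \cite{LXZ} gave a subword formula for the dual classes on any $G/P$. This is the closest earlier result. It corresponds to the case $e=0$, $J=\emptyset$ of Theorems \ref{main B} and \ref{main P}, and we take from it the functions $\sP,\sQ$ (with $\hbar$ negated) and the idea of specializing $\lambda$. Outside type $A$, we know of no earlier formula for $e\ne0$, even in cohomology.

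Our proof follows Su's plan of acting on the stable basis by correspondences attached to simple roots. The main additional step is to realize the elliptic Demazure--Lusztig operators of \cite{RW1} by explicit elliptic correspondences on $X$. This gives control of supports, and it is needed because $H_T^*(X)$ is not generated by tautological classes in general. The underlying variety is the one used for braid group actions in \cite{Ri}. The passage from $F$ to $X$ is related to the induction theorem of Kazhdan and Lusztig \cite{KL}.

Theorem \ref{mirror} is the 3d mirror symmetry predicted by Okounkov (see \cite[\S1.2]{BR}), for the dual pairs of \cite{BLPW,HKM}. It was proved for Grassmannians and full flags of type $A$ in \cite{RSVZ1,RSVZ2}, for $I=J=\emptyset$ in all types in the language of elliptic Schubert classes in \cite{RW2}, and for type $A$ bow varieties by Botta and Rim\'anyi \cite{BR}. As in \cite{BR}, we reduce to full flags by specializing parameters. To our knowledge, the remaining cases are new. Throughout, the K\"ahler parameters are those coming from $G/P_I$. If $X_I$ has further line bundles, we do not treat the extra parameters.

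Section \ref{sec stable} sets up the stable basis, and Section \ref{sec proof} proves Theorem \ref{main B}. Section \ref{sec app} contains three applications: Theorem \ref{main P}, mirror symmetry together with a duality interface, and the extension of Su's cohomological formula to all nilpotent elements.

\section{Stable basis}\label{sec stable}

We write $w_0=w_\Delta$, $\rho=\rho_\Delta$ and $R(w)=R^+\cap -wR^+$. The Chern class of $G\times_B\mathbb C_\nu$ is denoted by $x_\nu$ and is extended linearly in $\nu$. We use the splitting principle freely on $X_I$. The superscript $I$ is omitted when $I=\emptyset$.

\subsection{Geometry of Slodowy varieties}

\subsubsection{Fixed loci}
Every $G$-equivariant map from a smooth variety to $\fg$ is transversal to $e+\fg^f$. So $X_I$ is smooth, and its normal bundle in $T^*(G/P_I)$ is the trivial bundle $\fg/\fg^f$. The group $\mathbb C^*$ contracts the slice to $e$, so $X_I^T$ is projective.

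Let $w$ be minimal in $W_JwW_I$. Then $L\cap wP_Iw^{-1}$ is the standard parabolic subgroup of $L$ with simple roots $J\cap wI$. The part $F^I_w$ of $X_I^A$ over $LwP_I/P_I$ is the corresponding Slodowy variety of $L$, which may be empty. For $I=\emptyset$ we have $F_w=F$ and $x_\nu|_w=\xi_{w\nu}$.

\subsubsection{Chambers and leaves}
The chamber $-$ consists of the cocharacters of $A$ that are negative on $\fu$, and $+$ is its opposite. We use the chamber $-$ unless we say otherwise. Let $P_J^-$ and $B^-$ be opposite to $P_J$ and $B$. The attracting set $\Leaf(F^I_w)$ consists of the points $(gP_I,\zeta)\in X_I$ with $g\in P_J^-wP_I$ and $\zeta\in\mathfrak p_J^-$. Hence
\[
Z^I_w:=\bigcup_{v\ge w}\Leaf(F^I_v)=\{(gP_I,\zeta)\in X_I\mid g\in\overline{B^-wP_I},\ \zeta\in\mathfrak p_J^-\}
\]
is closed. Here $v$ runs over minimal representatives and $\ge$ is the Bruhat order.

\subsubsection{Normal bundles}
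Put $\Sigma_w=w(R^+\setminus R_I)\setminus R_J$, and let $[t]$ stand for a line bundle with Chern class $t$. The repelling part of the normal bundle of $F^I_w$ is
\begin{equation}\label{normal}
N^I_w=\sum_{\beta\in\Sigma_w,\ \beta<0}[-\xi_\beta]+\sum_{\beta\in\Sigma_w,\ \beta>0}[\xi_\beta-\hbar]-\fu/\fu^f .
\end{equation}
The bundle $L\times_{B\cap L}\fu$ is trivial. So for $I=\emptyset$ the elliptic Euler class of \eqref{normal} is
\begin{equation}\label{euler}
\Theta(N_w)=\Theta(\fu^f)\prod_{\beta\in R(w)}\frac{\theta(\xi_\beta)}{\theta(\xi_\beta-\hbar)} .
\end{equation}

\subsection{Elliptic stable basis}

\subsubsection{Elliptic classes}
Fix a complex elliptic curve $E$ and normalize $\theta'(0)=1$. We use equivariant elliptic cohomology as in \cite{AO,Ok}. A class on $Y$ is a section of a line bundle on the scheme $\Ell_T(Y)$, which lies over $\cE_T=\operatorname{cochar}(T)\otimes E$. It is supported on a closed invariant subset if it vanishes on the complement.

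A bundle $V$ with Chern roots $t_i$ has Euler class $\Theta(V)=\prod\theta(t_i)$. By the theorem of the cube, the line bundle of which $\prod\theta(t_i)^{n_i}$ is a section depends only on the quadratic form $\sum n_it_i^2$, called its \emph{index}. We write $q(V)$ for the index of $\Theta(V)$. Proper push-forward subtracts the index of the relative tangent bundle.

Except in Corollary \ref{interface}, we work over $\cE_A\times U$, where $U$ is a small ball around a generic value of $(\hbar,\lambda)$. Summands of an index that involve only $\hbar$ and $\lambda$ can then be ignored. If $A$ acts trivially on $Y$, the structure sheaf of $\Ell_T(Y)$ over $\cE_A\times U$ is $H^*(Y^T)\otimes\mathcal O$.

Let $\mathcal M$ be the field of meromorphic functions of $(a,\lambda,\hbar)$, and put
\[
\cH(Y)=H_T^*(Y)\otimes_{H_T^*(\mathrm{pt})}\mathcal M=H^*(Y^T)\otimes\mathcal M .
\]
We record a class in $\cH(Y)$ by restricting it to $Y^T$ and writing sections as quasi-periodic functions. All restriction formulas are identities in these spaces. In them, elliptic push-forward is cohomological push-forward, preceded by multiplication by the Riemann--Roch class $\prod t_i/\theta(t_i)$ of the relative tangent bundle.

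\subsubsection{The line bundle}
Let $\cS^I_\lambda$ be the line bundle on $\Ell_T(X_I)$ with index
\[
q_I(\lambda)=\sum_{\alpha\in R^+\setminus R_I}(x_\alpha^2-\hbar x_\alpha)+2x_\lambda-q(\fu/\fu^f).
\]
This is the Thom bundle of $T(G/P_I)$ times the K\"ahler line bundle at $\lambda-\hbar(\rho-\rho_I)$, twisted by a bundle from $\cE_T$. Such a twist does not affect stable envelopes.

The class $\xi_\nu-\langle\nu,a\rangle$ does not involve $a$. Up to sign, the elements of $\Sigma_w$ are the roots in $R^+\setminus(R_J\cup wR_I^+)$, whose sum restricts to $2\rho-2w\rho_I$ on $\fa$. So \eqref{normal} gives
\begin{equation}\label{source}
q_I(\lambda)|_w-q(N^I_w)=2\langle w(\lambda-\hbar\rho_I)+\hbar\rho,\,a\rangle+(\text{terms not involving }a).
\end{equation}
For $\nu\in\mathfrak h^*$, let $\cN_\nu$ be the degree zero line bundle on $\cE_A$ with index $2\langle\nu+\hbar\rho,a\rangle$.

\subsubsection{Stable basis}
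Since \eqref{source} has no term quadratic in $a$, the bundle $\cS^I_\lambda$ is attractive in the sense of \cite{Ok}. The stable envelope is the unique correspondence for this bundle that is supported on the full attracting set and agrees with the class of the attracting manifold away from the lower strata. It exists, and is regular outside a resonant locus of parameters $(\hbar,\lambda)$, by \cite[Theorem 1]{Ok}. For each fixed $\hbar$, a generic $\lambda$ is nonresonant, because $\lambda$ can move in an ample direction. By \eqref{source}, the resulting map has the following properties.

\begin{thm}[\cite{Ok}]\label{exist}
The stable envelope gives $\mathcal M$-linear maps $\stab^I_\lambda(w,\cdot):\cH(F^I_w)\to\cH(X_I)$. For $m\in H^*((F^I_w)^T)$, the class $\stab^I_\lambda(w,m)$
\begin{enumerate}
\item is a holomorphic section of $\cS^I_\lambda\otimes\cN_{w(\lambda-\hbar\rho_I)}^{-1}$ over $\cE_A\times U$,
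\item is supported on $Z^I_w$,
\item restricts to $\Theta(N^I_w)\,m$ on $F^I_w$.
\end{enumerate}
\end{thm}

\begin{rem}
Take any torus $A'$ centralizing an $\mathfrak{sl}_2$-triple, and any generic cocharacter of $A'$. After conjugation, the centralizer of $A'$ is a standard Levi subgroup $L$, and the cocharacter is negative on $\fu$. Then $A'\subset A$ has the same fixed locus and leaves as $A$, and its stable envelope is obtained by restricting $a$. Thus our setting covers all such tori and all chambers.
\end{rem}

A \emph{stable class of type $(w,\lambda)$} on $X$ is a holomorphic section of $\cS_\lambda\otimes\cN_{w\lambda}^{-1}$ supported on $Z_w$. We repeat the uniqueness argument of \cite[\S3.5]{AO}, since we need it for the Bruhat order and for special $\lambda$.

\begin{lem}\label{unique}
Let $I\subset\Delta$ and $\lambda=\lambda'-\hbar\rho_I$, where $(\hbar,\lambda')$ is generic subject to $\lambda'_\alpha=0$ for $\alpha\in I$. Then a stable class of type $(w,\lambda)$ is determined by its restriction to $F_w$.
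\end{lem}

\begin{proof}
Let $v>w$ in $\JW$, and join $w$ to $v$ by an increasing chain of reflections. For regular dominant $\lambda$, the chain writes $w\lambda-v\lambda$ as a positive combination of positive roots. These are not all in $R_J$, as $v\notin W_Jw$. So $v\lambda-w\lambda$ is nonzero on $\fa$. Our $\lambda$ ranges over a linear space containing regular dominant weights. Hence $\cN_{v\lambda}\otimes\cN_{w\lambda}^{-1}$ is generically a nontrivial bundle of degree zero, and has no sections.

Let $\psi$ be a stable class with $\psi|_w=0$. Suppose it is supported on $Z=\bigcup_{v\in V}\Leaf(F_v)$, where $V\subset\{v\ge w\}$ is upward closed. Take $v$ minimal in $V$, and put $Z'=Z\setminus\Leaf(F_v)$. On $X\setminus Z'$, the class $\psi$ is the push-forward of a class $\psi_v$ on $\Leaf(F_v)\simeq F_v$. This class is unique, because $\psi|_v=\Theta(N_v)\psi_v$ and $\Theta(N_v)$ is not a zero divisor. If $v=w$, then $\psi_v=0$ by assumption. Otherwise, by \eqref{source}, $\psi_v$ is an $H^*(F^T)$-valued section of $\cN_{v\lambda}\otimes\cN_{w\lambda}^{-1}$, so it vanishes again. Thus $\psi$ is supported on $Z'$, and $\psi=0$ by induction.
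\end{proof}

\section{Restriction formula of the stable basis for $X$}\label{sec proof}

In this section $I=\emptyset$.

\subsection{The operators}
Fix a simple root $\alpha$, with reflection $s$ and fundamental weight $\omega$. Let
\[
\widehat X=\{(gB,g'B,\zeta)\mid (gB,\zeta)\in X,\ gP_{\{\alpha\}}=g'P_{\{\alpha\}}\},
\]
and let $\pi:\widehat X\to X$ be the $\mathbb P^1$-bundle that forgets $g'B$. Write $x_\nu$ and $x'_\nu$ for the Chern classes coming from the two flags. Put $x=x_\alpha$ and $\eta=x_\omega-x'_\omega$. Then $x'_\nu=x_\nu-\langle\nu,\alpha^\vee\rangle\eta$, and the relative tangent bundle of $\pi$ has Chern class $2\eta-x$.

The two-dimensional representation of $P_{\{\alpha\}}$ with highest weight $\omega$ gives a bundle on $\widehat X$. Its Chern roots are $x_\omega,\,x_\omega-x$, and also $x_\omega-\eta,\,x_\omega-x+\eta$. Comparing the two expressions for its index, we find that
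\begin{equation}\label{relation}
\text{the line bundle of index }2\eta(\eta-x)\text{ is trivial.}
\end{equation}

Let $\iota:\Gamma\hookrightarrow\widehat X$ be the locus where $\zeta\in\Ad_{g'}\fn_\emptyset$, and define $p:\Gamma\to X$ by $p(gB,g'B,\zeta)=(g'B,\zeta)$. The locus $\Gamma$ is the union of the smooth divisors $\{gB=g'B\}$ and $\{\zeta\in\Ad_g\fn_{\{\alpha\}}\}$, which have classes $\eta-x$ and $x-\hbar$. So it is the zero locus of a section of a line bundle with Chern class $\eta-\hbar$. The Thom class of this section defines a push-forward $\iota_*$. Set
\[
\sD_\alpha(\lambda)\psi=\pi_*\iota_*\big(\theta(\lambda_\alpha+\eta-x)\,p^*\psi\big),\qquad
\sT_s(\lambda)=\frac{\sD_\alpha(\lambda)}{\theta(\lambda_\alpha-\hbar)} .
\]
For $\alpha\in J$, the same construction for $L$ gives operators $\sD^L_\alpha$ and $\sT^L_s$ on $F$. Recall that for $y\in\JW$, either $ys\in\JW$ and $y\alpha\notin R_J$, or $y\alpha\in J$.

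\begin{prop}\label{local}
\leavevmode
\begin{enumerate}
\item $\sD_\alpha(\lambda)$ takes sections of $\cS_\lambda$ to sections of $\cS_{s\lambda}$.
\item If $y,ys\in\JW$, then
\[
(\sD_\alpha(\lambda)\psi)|_y=\frac{\theta(\hbar)\theta(\lambda_\alpha-\xi_{y\alpha})\,\psi|_y+\theta(\lambda_\alpha)\theta(\xi_{y\alpha}-\hbar)\,\psi|_{ys}}{\theta(\xi_{y\alpha})} .
\]
\item If $y\in\JW$ and $y\alpha\in J$, then $(\sD_\alpha(\lambda)\psi)|_y=\sD^L_{y\alpha}(y\lambda)(\psi|_y)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We compute indices modulo \eqref{relation}, so that $(x'_\alpha)^2=x^2$. The remaining positive roots are the weights of a representation of $P_{\{\alpha\}}$, so they contribute the same index for both flags. Hence $p^*\cS_\lambda$ has index $q_\emptyset(\lambda)-2(\lambda_\alpha-\hbar)\eta$. The theta factor and the two push-forwards add
\[
(\lambda_\alpha+\eta-x)^2+(\eta-\hbar)^2-x^2=2(\lambda_\alpha-\hbar)\eta-2\lambda_\alpha x+\lambda_\alpha^2+\hbar^2 .
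\]
The total is $q_\emptyset(s\lambda)+\lambda_\alpha^2+\hbar^2$.

(2) The $A$-fixed locus of $\pi^{-1}(F_y)$ consists of two sections, both contained in $\Gamma$. The map $p$ identifies them with $F_y$ and $F_{ys}$. On the first, $\eta=0$ and the normal class is $-\xi_{y\alpha}$. On the second, $\eta$ and the normal class both equal $\xi_{y\alpha}$. Since $\iota^*\iota_*$ is multiplication by $\theta(\eta-\hbar)$, localization along $\pi$ gives the formula.

(3) In this case $\pi^{-1}(F_y)$ is the variety $\widehat F$ for the root $y\alpha$. The section cutting out $\Gamma$, the map $p$ and the class $\eta$ restrict to their counterparts for $L$. Also $\lambda_\alpha=(y\lambda)_{y\alpha}$. The claim follows by base change.
\end{proof}

Let $\sS_\alpha=\pi_*\iota_*p^*$, formed in ordinary cohomology. By Lusztig \cite{Lu} (see also \cite{BMO}), the $\sS_\alpha$ and $x_\nu$ define an action on $H_T^*(X)$ of the graded affine Hecke algebra $\mathbb H$. That is, the $\sS_\alpha$ give an action of $W$, the Springer action, and
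\[
\sS_\alpha x_\nu-x_{s\nu}\sS_\alpha=\hbar\langle\nu,\alpha^\vee\rangle .
\]
Let $\widehat{\mathbb H}$ be the completion of $\mathbb H$ by degree, with meromorphic functions of $\lambda$ as scalars. It embeds in the twisted group algebra of $W$ over the fraction field of power series in the $x_\nu$ and $\hbar$, by
\[
\sS_\alpha\mapsto\frac{\hbar}{x}+\frac{x-\hbar}{x}\,\delta_\alpha,\qquad\text{where }\delta_\alpha x_\nu=x_{s\nu}\delta_\alpha .
\]

\begin{prop}\label{coxeter}
The operator $\sT_s(\lambda)$ is given by \eqref{T}, with $x_\alpha$ in place of $\xi_\alpha$. These operators extend to operators $\sT_v(\lambda)$ on $\cH(X)$, for $v\in W$, with $\sT_1=1$ and $\sT_{vv'}(\lambda)=\sT_v(v'\lambda)\sT_{v'}(\lambda)$. The same holds for $L$.
\end{prop}

\begin{proof}
All the operators are meromorphic, so it suffices to compare their expansions at $a=0$, $\hbar=0$. By Riemann--Roch, $\sD_\alpha(\lambda)\psi$ is the cohomological push-forward of $\kappa\,p^*\psi$, where
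\[
\kappa=\theta(\lambda_\alpha+\eta-x)\,\frac{\theta(\eta-\hbar)}{\eta-\hbar}\,\frac{x-2\eta}{\theta(x-2\eta)} .
\]
Expand $\kappa$ in the Chern classes of the two flags. A term $c(x_\bullet)c'(x'_\bullet)$ contributes the operator $c\,\sS_\alpha c'$. So $\sD_\alpha(\lambda)$ acts through an element of $\widehat{\mathbb H}$, whose image in the twisted group algebra is
\[
\frac{\hbar}{x}\,\kappa|_{\eta=0}+\frac{x-\hbar}{x}\,\kappa|_{\eta=x}\,\delta_\alpha
=\theta(\lambda_\alpha-\hbar)\big(\sP(x,\lambda_\alpha)+\sQ(x,\lambda_\alpha)\delta_\alpha\big).
\]
Substituting $\delta_\alpha=(x-\hbar)^{-1}(x\sS_\alpha-\hbar)$ gives \eqref{T}. The elements $\sP(x,\lambda_\alpha)+\sQ(x,\lambda_\alpha)\delta_\alpha$, followed by the substitution $\lambda\mapsto s\lambda$, are the elliptic Demazure--Lusztig operators. They satisfy the Coxeter relations of $W$ by \cite{RW1}; see \cite[\S3]{LXZ} for this normalization, with $\hbar$ negated. Hence the relations hold in $\widehat{\mathbb H}$, and therefore on $\cH(X)$.
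\end{proof}

Let $w^*=w_Jw_0$ be the longest element of $\JW$. Every other $w\in\JW$ has a simple reflection $s$ with $ws\in\JW$ and $ws>w$. The leaf of $F_{w^*}$ is closed, so $\stab_\lambda(w^*,m)$ is the push-forward of $m$ from this leaf. The next lemma produces all the other stable envelopes from this one.

\begin{lem}\label{descent}
If $w\in\JW$ and $ws<w$, then
\[
\sD_\alpha(\lambda)\stab_\lambda(w,m)=\theta(\lambda_\alpha)\stab_{s\lambda}(ws,m).
\]
Moreover, for $m\in H^*(F^T)$, the class $\stab_\lambda(w,m)$ is a stable class of type $(w,\lambda)$ wherever $\theta(\lambda_\gamma)\neq0$ for all roots $\gamma$.
\end{lem}

\begin{proof}
We have $ws\in\JW$ and $\overline{B^-wB}\,P_{\{\alpha\}}=\overline{B^-wsB}$. Therefore $\pi(p^{-1}Z_w)\subset Z_{ws}$. Together with Proposition \ref{local}(1) and $(ws)(s\lambda)=w\lambda$, this shows that $\sD_\alpha(\lambda)$ takes stable classes of type $(w,\lambda)$ to stable classes of type $(ws,s\lambda)$.

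Put $\beta=ws\alpha$, so that $R(w)=R(ws)\sqcup\{\beta\}$. The class $\stab_\lambda(w,m)$ vanishes on $F_{ws}$. By Proposition \ref{local}(2) and \eqref{euler}, the left side of the identity restricts on $F_{ws}$ to
\[
\theta(\lambda_\alpha)\frac{\theta(\xi_\beta-\hbar)}{\theta(\xi_\beta)}\Theta(N_w)\,m=\theta(\lambda_\alpha)\Theta(N_{ws})\,m .
\]
So the identity follows from Lemma \ref{unique}. The last claim follows by descending induction from $w^*$.
\end{proof}

\subsection{Proof of Theorem \ref{main B}}
Put $\Phi(\lambda)=n_{w^*}(\lambda)\stab_\lambda(w^*,\cdot)$. For every $v\in W$, define
\[
\Phi_v(\lambda)=\sT_{v^{-1}w^*}(\lambda')\,\Phi(\lambda'):\cH(F)\to\cH(X),\qquad \lambda'=(w^*)^{-1}v\lambda .
\]
By Proposition \ref{coxeter}, for every $v\in W$ and every simple reflection $s$,
\begin{equation}\label{permute}
\sT_s(\lambda)\Phi_v(\lambda)=\Phi_{vs}(s\lambda).
\end{equation}

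\begin{lem}\label{induced}
For $w\in\JW$ and $u\in W_J$, we have $\Phi_{uw}(\lambda)\,m=n_w(\lambda)\stab_\lambda\big(w,\sT^L_{u^{-1}}(uw\lambda)\,m\big)$.
\end{lem}

\begin{proof}
If $ws<w$, then $n_w(\lambda)=n_{ws}(s\lambda)\,\theta(\lambda_\alpha-\hbar)/\theta(\lambda_\alpha)$. So the case $u=1$ follows from \eqref{permute} and Lemma \ref{descent}, by descending induction on $w$.

Let $J^*=-w_0J=(w^*)^{-1}J$. The map $\Phi(\lambda)$ vanishes on every $F_y$ with $y\ne w^*$. On $F_{w^*}$ it is multiplication by $n_{w^*}(\lambda)\Theta(N_{w^*})$. This is a scalar, because the product in \eqref{euler} then runs over all roots of $\fu$. It is also invariant under the action of $W_{J^*}$ on $\lambda$. For $\alpha\in J^*$ we have $w^*s\notin\JW$, so $ys\ne w^*$ for all $y\in\JW$. Parts (2) and (3) of Proposition \ref{local} now give
\begin{equation}\label{top}
\sT_{u'}(\lambda)\Phi(\lambda)=\Phi(u'\lambda)\,\sT^L_{w^*u'(w^*)^{-1}}(w^*\lambda)
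\end{equation}
for the simple reflections $u'\in W_{J^*}$, and hence for all $u'\in W_{J^*}$.

For $v=uw$, write $v^{-1}w^*=(w^{-1}w^*)u'$ with $u'=(w^*)^{-1}u^{-1}w^*$. Applying \eqref{top} at the point $\lambda'$ gives $\Phi_{uw}(\lambda)=\Phi_w(\lambda)\sT^L_{u^{-1}}(uw\lambda)$.
\end{proof}

Suppose $y,ys\in\JW$. Solve Proposition \ref{local}(2) for $\psi|_{ys}$ and use \eqref{permute}. For every $v\in W$, this gives
\[
\Phi_v(\lambda)|_{ys}=\sP(\lambda_\alpha,\xi_{y\alpha})\,\Phi_v(\lambda)|_y+\sQ(\lambda_\alpha,\xi_{y\alpha})\,\Phi_{vs}(s\lambda)|_y .
\]
Now let $y=\sigma_1\cdots\sigma_l$ be as in the theorem. All prefixes of this word lie in $\JW$, so we can remove its letters one at a time, starting from the right. Let $K$ record the steps at which we choose the second term. We obtain
\[
\Phi_w(\lambda)|_y=\sum_K\ \prod_{j\notin K}\sP(\mu_j,\xi_{\beta_j})\prod_{j\in K}\sQ(\mu_j,\xi_{\beta_j})\cdot\Phi_{w\sigma_K^{-1}}(\sigma_K\lambda)|_1 .
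\]
Among the stable envelopes, only that of $F_1$ is nonzero on $F_1$. So by Lemma \ref{induced} and \eqref{euler}, the last factor vanishes unless $w\sigma_K^{-1}\in W_J$, and in that case it equals $\Theta(\fu^f)\sT^L_{\sigma_Kw^{-1}}(w\lambda)$. Since $\Phi_w(\lambda)=n_w(\lambda)\stab_\lambda(w,\cdot)$, the theorem follows. \qed

\section{Applications}\label{sec app}

\subsection{Parabolic Slodowy varieties}
Let $Y=\{(gB,\zeta)\in X\mid\zeta\in\Ad_g\fn_I\}$. The inclusion $i:Y\to X$ is the zero locus of a transversal section of a bundle with Chern roots $x_\alpha-\hbar$, for $\alpha\in R_I^+$. The projection $r:Y\to X_I$ is a $P_I/B$-bundle. Put $\sI=i_*r^*$. For $e=0$, this is the elliptic version of the map $D_2$ of \cite{Su}.

For a minimal double coset representative $y$, the same construction for $L$ and the subset $J\cap yI$ gives $\sI_y=i_{y*}r_y^*:\cH(F^I_y)\to\cH(F)$. On $F_y$, the $A$-fixed part of the above bundle is the one that defines $i_y$. So the excess intersection formula gives
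\begin{equation}\label{excess}
(\sI\psi)|_y=\prod_{\beta\in yR_I^+\setminus R_J}\theta(\xi_\beta-\hbar)\cdot\sI_y(\psi|_y).
\end{equation}
Let $\int_{r_y}$ denote cohomological push-forward, and let $\beta$ run over $R^+_{J\cap yI}$. We have $i_y^*\sI_ym=\prod\theta(\xi_\beta-\hbar)\,r_y^*m$. Also, $\int_{r_y}\prod(\hbar-\xi_\beta)$ is the Euler characteristic of the fiber of $r_y$. Hence
\begin{equation}\label{inverse}
m=\frac1{|W_{J\cap yI}|}\int_{r_y}\prod_{\beta}\frac{\hbar-\xi_\beta}{\theta(\xi_\beta-\hbar)}\cdot i_y^*\,\sI_ym .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main P}]
By \eqref{excess}, it suffices to show that for $m\in H^*((F^I_w)^T)$,
\[
\sI\stab^I_\lambda(w,m)=\stab_{\lambda-\hbar\rho_I}(w,\sI_wm).
\]
For generic $(\hbar,\lambda)$, no $\theta((\lambda-\hbar\rho_I)_\gamma)$ vanishes, since $\rho_I$ pairs nontrivially with every coroot of $R_I$. The class $\sI_wm$ does not involve $a$. So by Lemma \ref{descent}, the right side is a stable class of type $(w,\lambda-\hbar\rho_I)$.

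The left side is a stable class of the same type. Indeed, it is supported on $r^{-1}Z^I_w\subset Z_w$, and
\[
q_I(\lambda)+\sum_{\alpha\in R_I^+}(x_\alpha-\hbar)^2=q_\emptyset(\lambda-\hbar\rho_I)+|R_I^+|\,\hbar^2 .
\]

The roots in $wR_I^+$ are positive, so \eqref{normal} gives
\[
i_w^*N_w=r_w^*N^I_w+\sum_{\beta\in wR_I^+\setminus R_J}[\xi_\beta-\hbar].
\]
By \eqref{excess} and the projection formula, both sides restrict to $\Theta(N_w)\sI_wm$ on $F_w$. They are equal by Lemma \ref{unique}.
\end{proof}

The formula of Theorem \ref{main B} can be evaluated at $\lambda-\hbar\rho_I$ term by term. Indeed, if $\sT^L_u$ is computed from a reduced word, the denominators that involve the K\"ahler parameter are of the form $\theta(\lambda_\gamma)$ or $\theta(\lambda_\gamma-\hbar)$ with $\gamma>0$. None of these vanishes identically after the substitution.

\subsection{Mirror symmetry}
Let $e$ be regular in $\mathfrak l$, with $h=2\rho_J^\vee$. Then $F$ is a point and $\xi_\nu=\langle\nu,a+\hbar\rho_J^\vee\rangle$. For $\alpha\in J$ we have $\xi_\alpha=\hbar$ and $\sS_\alpha=1$, so $\sT^L_u=1$ by \eqref{T}. The variety $F^I_w$ is a point if $J\cap wI=\emptyset$, and is empty otherwise. This condition is symmetric under $(J,I,w)\mapsto(I,J,w^{-1})$.

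Let $M^{J,I}_{w,y}(a,\lambda,\hbar)$ be the left side of Theorem \ref{mirror}. For $I=J=\emptyset$ we write it as $M_{w,y}(z,\lambda,\hbar)$, with $z\in\mathfrak h$. Put
\[
\phi(\mu,\beta)=\frac{\theta(\hbar)\theta(\mu-\beta)}{\theta(\mu)\theta(\beta)},\qquad
\chi(\beta)=\frac{\theta(\beta+\hbar)\theta(\beta-\hbar)}{\theta(\beta)^2} .
\]
Take $w,y\in\JW$ with $ws<w$, and put $\beta=\xi_{y\alpha}$. Restrict the identity of Lemma \ref{descent} to $F_y$ and divide by $\theta(\lambda_\alpha)\Theta(N_y)$. Proposition \ref{local} and \eqref{euler} give
\begin{equation}\label{right}
M^{J,\emptyset}_{ws,y}(a,s\lambda)=\phi(\lambda_\alpha,\beta)\,M^{J,\emptyset}_{w,y}(a,\lambda)+\epsilon\,M^{J,\emptyset}_{w,ys}(a,\lambda),\qquad
\epsilon=\begin{cases}1&\text{if }ys>y,\\ \chi(\beta)&\text{if }ys<y.\end{cases}
\end{equation}
If $y\alpha\in J$, then $\beta=\hbar$ and the last term is to be omitted. The initial condition is $M^{J,\emptyset}_{w^*,y}=\delta_{w^*,y}$. In particular, $M_{w,y}$ has poles only where some $\theta(\langle\gamma,z\rangle)$ or $\theta(\lambda_\gamma)$ vanishes. So the specializations below are defined.

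\begin{prop}\label{specialize}
For fixed points $w,y$ of $X(J,I)$,
\begin{align}
M^{J,I}_{w,y}(a,\lambda,\hbar)&=M_{w_Jw,\,w_Jy}(a-\hbar\rho_J^\vee,\ \lambda-\hbar\rho_I,\ \hbar),\label{minus}\\
\frac{\stab_+(w)|_y}{\stab_+(y)|_y}(a,\lambda,\hbar)&=M_{w_0ww_I,\,w_0yw_I}\big(w_0(a+\hbar\rho_J^\vee),\ \lambda-\hbar\rho_I,\ \hbar\big).\label{plus}
\end{align}
\end{prop}

\begin{proof}
By Theorem \ref{main P}, it suffices to prove \eqref{minus} for $I=\emptyset$. Consider the recursion \eqref{right} for $T^*(G/B)$ and the pair $(w_Jw,w_Jy)$, at the point $z=a-\hbar\rho_J^\vee=w_J(a+\hbar\rho_J^\vee)$. We have $w_Jws<w_Jw$ and $\langle w_Jy\alpha,z\rangle=\xi_{y\alpha}$.

If $ys\in\JW$, then $w_Jys>w_Jy$ exactly when $ys>y$. If $y\alpha\in J$, then $w_Jys<w_Jy$, and the last term vanishes because $\chi(\hbar)=0$. So the two sides of \eqref{minus} satisfy the same recursion. They agree for $w=w^*$, since $w_Jw^*=w_0$. This proves \eqref{minus}.

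A lift of $w_0w_J$ to $G$ carries $J$ to $J^*=-w_0J$, and maps $X(J,I)$ isomorphically onto $X(J^*,I)$. It sends $a$ to $w_0a$ and the chamber $+$ to the chamber $-$. It preserves $\cS^I_\lambda$ up to a twist from $\cE_T$. Since $J\cap wI=\emptyset$, the element $w_Jww_I$ is the longest in $W_JwW_I$. So the image of the fixed point $w$ has minimal representative $w_0w_Jww_I$. Now \eqref{plus} follows from \eqref{minus}, using $w_{J^*}w_0w_J=w_0$ and $\rho^\vee_{J^*}=-w_0\rho_J^\vee$.
\end{proof}

The next statement is the duality of Rim\'anyi and Weber \cite{RW2} in our normalization. We include their argument, which compares two recursions.

\begin{prop}\label{full}
For $w,y\in W$,
\[
M_{w,y}(z,\lambda,\hbar)=(-1)^{l(y)-l(w)}M^\vee_{w_0y^{-1},\,w_0w^{-1}}(w_0\lambda,-z,-\hbar).
\]
\end{prop}

\begin{proof}
Regard the roots $\beta_j$ as functions of $z$. Theorem \ref{main B} and \eqref{euler} give
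\[
M_{w,y}=\frac1{n_w(\lambda)}\sum_{\sigma_K=w}\ \prod_{j\notin K}\phi(\beta_j,\mu_j)\prod_{j\in K}\frac{\theta(\mu_j-\hbar)}{\theta(\mu_j)} .
\]
Let $sy>y$, and put $\mu=\langle w\lambda,\alpha^\vee\rangle$. Apply this formula to a reduced word for $sy$ that begins with $s$. The first letter contributes $\phi(\langle\alpha,z\rangle,\mu)$ if $1\notin K$, and $\theta(\mu+\hbar)/\theta(\mu)$ if $1\in K$. The ratio $n_{sw}/n_w$ equals $\theta(\mu-\hbar)/\theta(\mu)$ if $sw>w$, and $\theta(\mu)/\theta(\mu+\hbar)$ if $sw<w$. Hence
\[
M_{w,sy}(z,\lambda)=\phi(\langle\alpha,z\rangle,\mu)\,M_{w,y}(sz,\lambda)+\epsilon'\,M_{sw,y}(sz,\lambda),\qquad
\epsilon'=\begin{cases}1&\text{if }sw<w,\\ \chi(\mu)&\text{if }sw>w.\end{cases}
\]
Now apply \eqref{right} for the dual root system to the pair $(w_0y^{-1},w_0w^{-1})$, with parameters $(w_0\lambda,-sz,-\hbar)$. Negating $\hbar$ negates $\phi$ and fixes $\chi$. The result is the same recursion for the right side of the proposition. Both sides equal $\delta_{w,1}$ when $y=1$, so they agree.
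\end{proof}

\begin{proof}[Proof of Theorem \ref{mirror}]
By \eqref{minus} and Proposition \ref{full},
\[
M^{J,I}_{w,y}(a,\lambda,\hbar)=(-1)^{l(y)-l(w)}M^\vee_{w_0y^{-1}w_J,\ w_0w^{-1}w_J}\big(w_0(\lambda-\hbar\rho_I),\ -a+\hbar\rho_J^\vee,\ -\hbar\big).
\]
By \eqref{plus} for $X^\vee(I,J)$ at the point $(\lambda,-a,-\hbar)$, this is the right side of the theorem.
\end{proof}

Okounkov proposed that the two stable bases should come from a single class on the product, called the duality interface (see \cite[\S1.4]{BR}). This follows from Theorem \ref{mirror}. Let $\mathfrak P$ be the vector space of triples $(a,\lambda,\hbar)$. Pull back the elliptic cohomology schemes of $X(J,I)$ and $X^\vee(I,J)$ to $\mathfrak P$, the second through $(\lambda,-a,-\hbar)$. Write $\cS$ and $\cS^\vee$ for their attractive line bundles.

\begin{cor}\label{interface}
On the fiber product of these schemes over $\mathfrak P$, the bundle $\cS\boxtimes\cS^\vee$ has a holomorphic section whose restrictions to $X(J,I)\times\{w^{-1}\}$ and $\{y\}\times X^\vee(I,J)$ are, respectively,
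\[
(-1)^{l(w)}\,\stab^\vee_+(w^{-1})|_{w^{-1}}\cdot\stab_-(w)\qquad\text{and}\qquad(-1)^{l(y)}\,\stab_-(y)|_y\cdot\stab^\vee_+(y^{-1}).
\]
\end{cor}

\begin{proof}
The fixed locus in $X(J,I)$ of any closed subgroup of $T$ has a Bia\l ynicki-Birula decomposition into affine spaces, so it is equivariantly formal. Hence the direct image of $\cS$ on $\mathfrak P$ is locally free. Restriction to the fixed points is an isomorphism on it, away from the zeros of $\theta$ of the tangent weights. The same holds for $\cS^\vee$.

By Theorem \ref{mirror}, the two prescriptions agree at each point $(y,w^{-1})$. So they define a meromorphic section of the tensor product of the two direct images. By the first prescription, each polar hypersurface lies in the resonant locus of $X(J,I)$ or comes from a tangent weight of $X^\vee(I,J)$. In either case it is independent of $a$ and is not of the form $\hbar=\mathrm{const}$. By the second prescription, it is also independent of $\lambda$. No such hypersurface exists, so the section is holomorphic.
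\end{proof}

\subsection{Restriction formula in cohomology}
Let $e$ be arbitrary again, and take $I=\emptyset$. Write $\eu$ for the equivariant Euler class, and $\sS_u$ for the Springer action of $u$. For $m\in H^*_{\mathbb C^*}(F)$, let $\stab^{\mathrm{coh}}(w,m)\in H_T^*(X)$ be the stable envelope of \cite[Theorem 3.3.4]{MO}, with the sign chosen so that it restricts to $\eu(N_w)m$ on $F_w$. It is supported on $Z_w$. Its restriction to any other $F_y$ has degree in $a$ less than $\operatorname{rk}N_y=\dim\fu^f$.

\begin{thm}\label{coh}
In the notation of Theorem \ref{main B},
\[
\stab^{\mathrm{coh}}(w,m)|_y=\frac{\eu(\fu^f)}{\prod_{j=1}^l(\xi_{\beta_j}-\hbar)}\sum_{K:\ \sigma_K\in W_Jw}(-\hbar)^{l-|K|}\prod_{j\in K}\xi_{\beta_j}\cdot\sS_{\sigma_Kw^{-1}}\,m .
\]
\end{thm}

\begin{proof}
Parts (2) and (3) of Proposition \ref{local} hold in cohomology, by the same proof, with $\theta(t)$ replaced by $t$. Divide them by $\lambda_\alpha$ and let $\lambda_\alpha\to\infty$. This gives the corresponding formulas for $\sS_\alpha$, with $\sP$ and $\sQ$ replaced by $-\hbar/(\beta-\hbar)$ and $\beta/(\beta-\hbar)$.

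For $v\in W$, put $\Phi_v(m)=\sS_{v^{-1}w^*}\stab^{\mathrm{coh}}(w^*,m)$. The support and restriction computations in the proof of Lemma \ref{descent} show that, for $w\in\JW$, the class $\Phi_w(m)$ is supported on $Z_w$ and restricts to $\eu(N_w)m$ on $F_w$. The argument for \eqref{top} gives $\Phi_{uw}=\Phi_w\sS_{u^{-1}}$ for $u\in W_J$. Removing the letters of $y$ as in Section \ref{sec proof} then shows that $\Phi_w(m)|_y$ is given by the displayed formula.

If $y\ne w$, every $K$ in the sum is a proper subset, so this restriction has degree in $a$ less than $\dim\fu^f$. Thus $\Phi_w(m)-\stab^{\mathrm{coh}}(w,m)$ is supported on $Z_w$, and has degree less than $\operatorname{rk}N_y$ on every $F_y$. Apply the induction in the proof of Lemma \ref{unique} to this difference. At each step the restriction is divisible by $\eu(N_y)$, so it vanishes for degree reasons. Hence the difference is zero.
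\end{proof}

For $e=0$ and $J=\emptyset$, we have $\eu(\fu^f)=\prod_{\alpha>0}(\alpha-\hbar)$, and the sum runs over the subwords with product $w$. The polarization used in \cite{Su} multiplies the stable envelope by $(-1)^{l(w)}=(-1)^{|K|}$. With this sign, Theorem \ref{coh} becomes \cite[Theorem 1.1]{Su}.

\end{document}
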